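\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\K{\mathbb{K}}
\newcommand\T{\mathcal{T}}
\newcommand\A{\mathcal{A}}
\newcommand\LL{\mathcal{L}}
\newcommand\I{\mathcal{I}}
\newcommand\NN{\mathcal{N}}
\newcommand\bx{\mathbf{x}}
\newcommand\bz{\mathbf{z}}
\newcommand\bb{\mathbf{b}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\prank}{prank}
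\DeclareMathOperator{\arank}{arank}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[An almost polynomial inverse theorem]{An almost polynomial inverse theorem for the Gowers norms over $\F_p^n$ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ and every $k$, we show that a $1$-bounded function on $\F_p^n$ with $U^{k+1}$ norm at least $\delta$ has correlation at least $\delta^{(\log\log(1/\delta))^{C}}$ with a non-classical polynomial phase of degree at most $k$. The main new ingredient is a symmetrization theorem for multilinear forms in low characteristic. There is no obstruction to symmetrization when $p$ is odd. When $p=2$ there is a single family of obstructions, and we show that it cannot arise from a function.
\end{abstract}

\maketitle

\section{Introduction}

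The ergodic theory of $\F_p^\omega$-actions is governed by polynomials. This is the content of the inverse theorem of Bergelson, Tao and Ziegler \cite{btz1}, which those authors used in \cite{btz2} to evaluate multiple ergodic averages and to prove recurrence theorems of Khintchine type. Its finitary form, due to Tao and Ziegler \cite{tz1,tz2}, is the foundation of higher order Fourier analysis over finite fields.

The original proofs give no bounds. They also become much harder when the characteristic does not exceed the degree, a case which is excluded in \cite{btz2} and which covers every nonlinear degree over $\F_2$. In this paper we prove the finitary inverse theorem in all degrees and all characteristics, with bounds that are close to the conjectured ones.

\subsection{Inverse theorems and their bounds}

Fix a prime $p$. Vector spaces are finite-dimensional, and are over $\F_p$ unless we say otherwise. Write $e(t):=e^{2\pi it}$ and $e_p(t):=e(t/p)$.

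\begin{definition}[Gowers norms and polynomials]
Let $G$ be a finite abelian group. For $f:G\to\C$ put $\partial_hf(x):=f(x+h)\overline{f(x)}$, and for a tuple $h=(h_1,\dots,h_k)$ put $\partial_h:=\partial_{h_1}\cdots\partial_{h_k}$. The \emph{Gowers norm} is given by
$$\|f\|_{U^k}^{2^k}:=\E_{x\in G,\,h\in G^k}\,\partial_hf(x).$$
For $P:G\to\R/\Z$ put $\Delta_hP(x):=P(x+h)-P(x)$. We call $P$ a \emph{polynomial of degree at most $k$} if all its $(k+1)$-fold differences vanish. It is \emph{classical} if it takes values in $\frac1p\Z/\Z$, which we identify with $\F_p$.
\end{definition}

The inverse theorem says that if $f:\F_p^n\to\C$ is $1$-bounded and $\|f\|_{U^{k+1}}\geq\delta$, then $|\E f\,e(-P)|\geq c_{p,k}(\delta)>0$ for some polynomial $P$ of degree at most $k$. The polynomial Gowers inverse conjecture predicts that one can take $c_{p,k}(\delta)=(\delta/2)^{O_{p,k}(1)}$.

For $k=2$ the conjecture follows from the work of Green and Tao \cite{gt} and Samorodnitsky \cite{sam}, together with the proof of Marton's conjecture by Gowers, Green, Manners and Tao \cite{ggmt}. For $k=3$, Mili\'cevi\'c \cite{mil4} obtained a quasipolynomial bound $\exp(-\log^{O(1)}(1/\delta))$, and Green and Peluse \cite{gp} have recently proved the conjecture. For general $k$, the known bounds concern the high characteristic case $k<p$. There Gowers and Mili\'cevi\'c \cite{gm} gave an iterated exponential bound, and Mili\'cevi\'c \cite{milk} a quasipolynomial one.

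In low characteristic much less is known. Apart from the borderline case $k=p$ (see \cite{bsst}), quantitative results are due to Tidor \cite{tidor} for $k=3$ and to Mili\'cevi\'c \cite{mil56} for $p=2$ and $k=4,5$. We know of no bound in the literature for $U^7(\F_2^n)$ or for $U^5(\F_3^n)$.

The difficulty is as follows. The quantitative arguments produce a multilinear form which is approximately symmetric, and this form has to be replaced by the $k$-th derivative of a polynomial. When $k<p$ one averages over permutations of the variables. When $k\geq p$ one cannot divide by $k!$. Indeed, Mili\'cevi\'c \cite{milsym} found approximately symmetric forms over $\F_2$ which are far from all symmetric forms.

\subsection{New results}

Our main result has no restriction on the characteristic.

\begin{theorem}[Almost polynomial inverse theorem]\label{main}
For every prime $p$ and every $k\geq1$ there is a constant $C$ with the following property. Let $0<\delta\leq1/100$, and let $f:\F_p^n\to\C$ be $1$-bounded with $\|f\|_{U^{k+1}}\geq\delta$. Then there is a polynomial $P:\F_p^n\to\R/\Z$ of degree at most $k$ such that
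$$|\E_xf(x)e(-P(x))|\geq\delta^{(\log\log(1/\delta))^C}.$$
\end{theorem}

This falls short of the conjecture by the power of $\log\log(1/\delta)$ in the exponent. It improves on the results quoted above for all $k\geq4$ and all $p$.

To state the ingredients we need some terminology. Implied constants may depend on $p$ and on the number of variables. Given $K\geq2$, a quantity is \emph{moderate} if it is at most $K\log^{O(1)}(2K)$. A number is \emph{large} if it is at least $p^{-K'}$ with $K'$ moderate, and a set is \emph{dense} if its density is large. In any statement using these words, the exponent $O(1)$ in the conclusion depends on those in the hypotheses. With $K=\log(1/\delta)$, Theorem \ref{main} says that a large Gowers norm implies a large correlation.

A \emph{form of degree $k$} on a vector space $G$ is a multilinear map $\alpha:G^k\to\F_p$. For $k\geq2$, its \emph{partition rank} $\prank\alpha$ is the least number of terms in an expression of $\alpha$ as a sum of products of two forms in complementary non-empty sets of variables. We call $\alpha$ moderate if its partition rank is moderate, and write $\alpha\approx\alpha'$ if $\alpha-\alpha'$ is moderate. A linear form counts as moderate only if it is zero.

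\begin{theorem}[Symmetrization]\label{sym}
Let $\alpha$ be a form of degree $k\geq2$ such that $\gamma\alpha\approx\alpha$ for every permutation $\gamma$ of the variables.
\begin{itemize}
\item[(i)] If $p$ or $k$ is odd, then $\alpha\approx\sigma$ for some symmetric form $\sigma$.
\item[(ii)] If $p=2$ and $k=2j$, then $\alpha\approx\theta$ for a form $\theta$ which is symmetric in its first $k-1$ variables and satisfies
\begin{equation}\label{obst}
\theta(x)+\theta(x_1,\dots,x_{k-2},x_k,x_{k-1})=\sum_{\substack{|B|=j\\ k-1\in B,\ k\notin B}}q(x_B)\,q(x_{B^c})
\end{equation}
for some symmetric form $q$ of degree $j$. If $q$ is moderate, the conclusion of \textup{(i)} holds.
\end{itemize}
\end{theorem}

The example in \cite{milsym} is of the type \eqref{obst}, with $j=2$. We prove Theorem \ref{sym} in Sections \ref{symbol-sec} and \ref{sym-sec}.

If $P$ is a polynomial of degree at most $k$ on $G$, then $d^kP(h):=\Delta_{h_1}\cdots\Delta_{h_k}P$ is a symmetric form. Such forms are called \emph{integrable}. We say that a $1$-bounded function $f$ \emph{realizes} a form $\alpha$ if
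\begin{equation}\label{real}
\E_{x,h}\,\partial_hf(x)\,e_p(-\alpha(h))
\end{equation}
is large. (This average is always non-negative.) The next theorem, proved in Section \ref{int-sec}, shows in particular that the obstruction \eqref{obst} does not come from any function.

\begin{theorem}[Integration]\label{int}
If a form $\alpha$ of degree $k\geq2$ is realized by some function, then $\alpha\approx d^kP$ for a polynomial $P$ of degree at most $k$.
\end{theorem}

The form is supplied by the last ingredient. For a multilinear map $T:G_1\times\dots\times G_d\to H$ put
$$|T|:=-\log_p\mathbb P(T(x)=0).$$
We allow $d=0$, in which case $|T|$ is $0$ or $\infty$. An \emph{additive quadruple} is a solution of $v_1-v_2-v_3+v_4=0$.

\begin{theorem}[Linearization]\label{lin}
Let $\Phi$ be a function from a subset $A$ of a vector space $V$ to the space of multilinear maps $G_1\times\dots\times G_d\to H$. Suppose that a dense set of the additive quadruples of $V$ lie in $A$ and have $|\Phi(v_1)-\Phi(v_2)-\Phi(v_3)+\Phi(v_4)|$ moderate. Then there is an affine map $\Psi$ such that $|\Phi(v)-\Psi(v)|$ is moderate for a dense set of $v\in A$.
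\end{theorem}

The case $d=1$ is a version of a question of Kazhdan and Ziegler \cite{kz} and is closely tied to the $U^4$ theory; see \cite{mil4}. We prove Theorem \ref{lin} in Sections \ref{local-sec} and \ref{lin-sec}, and deduce Theorem \ref{main} in Section \ref{main-sec}.

\begin{remark}
Several earlier ideas enter the proof. Section \ref{local-sec} uses a random linear projection, as in the algebraic dependent random choice of \cite{gm}, and the majority argument of Blum, Luby and Rubinfeld \cite{blr}. Taylor expansion at a generic point over an extension field, used in Section \ref{symbol-sec}, comes from the work of Cohen and Moshkovitz \cite{cm} and Moshkovitz and Zhu \cite{mz}. Symmetrizing one variable at a time, and repeating a variable in characteristic two, go back to \cite{tidor,mil56}.
\end{remark}

\section{Ranks and polynomials}\label{prelim-sec}

We use the following known results, as well as the Balog--Szemer\'edi--Gowers theorem, Pl\"unnecke's inequality and Ruzsa's covering lemma \cite{tv}.

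\begin{itemize}
\item[(A)] If a subset $A$ of a vector space has $|A+A|\leq L|A|$, then it is covered by $(2L)^{O(1)}$ cosets of a subspace of size at most $|A|$ \cite{ggmt}. By the standard application to graphs, a partially defined map $V\to H$ which respects a dense set of additive quadruples agrees with an affine map on a dense set.
\item[(B)] Define $\arank\alpha:=-\log_p\E e_p(\alpha)$. This equals $|T|$, where $T:G^{k-1}\to G^*$ is obtained from $\alpha$ by leaving any one variable free. For $k\geq2$ one has $\arank\alpha\leq\prank\alpha\ll\arank\alpha$ \cite{cy}. The quasi-linear bound of \cite{mz} would also suffice.
\item[(C)] (Warning's theorem.) If some polynomials over $\F_p$ have a common zero and their degrees sum to $D$, then their common zeros have density at least $p^{-D}$.
\item[(D)] If $\alpha$ is symmetric in its first $p$ variables, then
$$\kappa\alpha(y,z):=\alpha(y,\dots,y,z)\qquad(p\text{ copies of }y)$$
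is a form of degree $k-p+1$. A symmetric form $\sigma$ with $k<p$ or $\kappa\sigma=0$ is the derivative of a classical polynomial. For $k\geq p$ one has $\kappa d^kP=-d^{k-p+1}(pP)$, and every polynomial of degree at most $k-p+1$ equals $pP$ for some $P$ of degree at most $k$ \cite{tz2}. In particular, all symmetric forms of degree at most $p$ are integrable.
\end{itemize}

Since $\E e_p(\alpha)\geq0$ for every form, (B) shows that $\alpha$ is moderate as soon as $\alpha(\cdot,z)$ is moderate for a dense set of values $z$ of some of its variables.

A function on $G_1\times\dots\times G_d$ is \emph{degenerate} if it is a sum of functions each of which is independent of some variable.

\begin{lemma}\label{rank}
Let $T,T'$ be multilinear maps on $G_1\times\dots\times G_d$.
\begin{itemize}
\item[(i)] The pair $(T,T')$ satisfies $|(T,T')|\leq|T|+|T'|$.
\item[(ii)] If $T$ agrees with a degenerate function on a set of density $p^{-K}$, then $|T|\leq2^dK$.
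\item[(iii)] Every set has a subset of relative density at least $p^{-|T|}$ on which $T$ agrees with a degenerate function.
\end{itemize}
\end{lemma}

\begin{proof}
With the other variables fixed, the zeros of $T$ and of $T'$ in one variable form subspaces. So the probability that both vanish does not increase if they are given independent copies of that variable. Doing this for each variable gives (i). In (ii), by Cauchy--Schwarz the set contains at least a proportion $p^{-2^dK}$ of the boxes $\prod\{x_l,x_l+h_l\}$, and the alternating sum over such a box gives $T(h)=0$. For (iii), note that $T(x)-T(x-a)$ is degenerate, and choose $a$ at random.
\end{proof}

\begin{lemma}\label{contract}
\begin{itemize}
\item[(i)] Suppose that a form of degree at least $2$ is obtained from a moderate form by identifying variables, one variable being left alone. Then it is moderate.
\item[(ii)] Let $\sigma$ be symmetric of degree $k>p$. If $\kappa\sigma\approx d^{k-p+1}Q$ for a polynomial $Q$, then $\sigma\approx d^kP$ for a polynomial $P$.
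\end{itemize}
\end{lemma}

\begin{proof}
For (i), take from each term of a decomposition the factor which omits the variable left alone. By (C), after the identification these factors vanish simultaneously on a dense set. Now apply (B).

In (ii), by (D) we may assume that $\kappa\sigma$ is moderate. Let $\kappa^n\sigma(y_1,\dots,y_n,z)$ be the form obtained by repeating each $y_i$ $p$ times. Take the largest $n\geq1$ for which it is non-zero; if there is none we are done by (D). This form is moderate by (i). Fix a basis, let $x_I^\circ$ be the coordinatewise product of the $x_l$ with $l\in I$, and put
$$\tau(x):=\sum_{\{I_1,\dots,I_n\}}\kappa^n\sigma(x^\circ_{I_1},\dots,x^\circ_{I_n},x_{(I_1\cup\dots\cup I_n)^c}),$$
summed over all families of $n$ disjoint sets of size $p$. Then $\tau$ is symmetric and moderate.

In computing $\kappa^n\tau$, only the families fixed by the cyclic shifts of the $n$ groups of repeated variables contribute modulo $p$. In such a family each group is either a member or disjoint from all members. In the second case the term vanishes, by the choice of $n$. Hence $\kappa^n\tau=\kappa^n\sigma$. As $\kappa\tau$ is moderate by (i), we may replace $\sigma$ by $\sigma-\tau$ and decrease $n$.
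\end{proof}

\section{Correction in the rank metric}\label{local-sec}

In this section and the next, $G=G_1\times\dots\times G_d$ with $d\geq1$. A \emph{product space} is a product $X=X_1\times\dots\times X_d$ of subspaces. A \emph{triple} consists of three points $y,y',y''$ which agree outside one coordinate $l$ and have $y''_l=y_l+y'_l$. The \emph{defect} of a function $L:G\to\Hom(V,H)$ on the triple is $\rank(L(y)+L(y')-L(y''))$.

We shall meet functions which have small defects on many product spaces. The next proposition corrects them on all these spaces by one rule, which depends on few sample points.

\begin{proposition}[Local correction]\label{local}
Let $L:G\to\Hom(V,H)$, let $r\geq1$, and put $J:=\lfloor\log_2r\rfloor+1$. There are functions $L_{\pi,b}:G\to\Hom(V,H)$, indexed by a random seed $\pi$ and by $b\in G^{m}$ with $m=O(J)$, with the following property.

Let $X$ be a product space on which all defects of $L$ are at most $r$. Then with probability at least $2^{-J}$ in $\pi$, there are $b\in X^m$ and a multilinear $\Psi$ on $X$ such that $\rank(\Psi-L)=O(r)$ everywhere on $X$, and $L_{\pi,b}=\Psi$ outside a subset of $X$ of density at most $4^{-d-1}$.
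\end{proposition}

Let $\theta>0$ be a small constant. Call $L$ \emph{$r$-good} on $X$ if there is a \emph{model} $L^*:X\to\Hom(V,H)$, all of whose defects are at most $r$, such that $\rank(L-L^*)\leq r$ outside a set of density $\theta$.

\begin{lemma}\label{core}
Let $0<\eps<1$ and $r\geq1$. There are functions $L_{\pi,b}$, with $b\in G^m$ and $m=O_\eps(1)$, such that $\rank(L_{\pi,b}-L)=O_\eps(r)$ everywhere and the following holds. If $L$ is $r$-good on $X$, and $\pi$, $b\in X^m$ and a triple in $X$ are chosen at random, then $L_{\pi,b}$ has defect $O(\eps r)$ on the triple with probability $1-O(\theta+\eps)$.
\end{lemma}

\begin{proof}
The construction will refer only to $L$, $\pi$ and the entries of $b$, which we call samples. The space $X$ enters only in the analysis, where all random points are uniform in $X$.

Write $\Hom(V,H)=W\otimes H$ with $W=V^*$, and put $\row(A):=\{\xi A:\xi\in H^*\}\subset W$. Call a random integer \emph{small} if it is $O(\eps r)$ with probability $1-O(\theta+\eps)$. Write $D\lesssim D'$ if $\dim((D+D')/D')$ is small. If $D_0,\dots,D_n$ are independent and identically distributed subspaces of a space of dimension $N$, then
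\begin{equation}\label{pin}
\E\dim\big((D_0+\dots+D_n)/(D_1+\dots+D_n)\big)\leq N/n,
\end{equation}
because the successive increments of dimension decrease in expectation. We apply this with $N=O_\eps(r)$, taking each new batch of samples large in terms of $\eps$ and the earlier batches.

\emph{Solutions on frames.} A \emph{$t$-frame} $\bx$ is a tuple of linear maps $\bx_l:\F_p^t\to G_l$. Given subspaces $R(y)\subset W$, an \emph{$R$-solution} on $\bx$ is a multilinear map $\psi:(\F_p^t)^d\to W\otimes H$ such that
\begin{equation}\label{row}
\row(\psi(c)-L(\bx c))\subset R(\bx c)\quad\text{whenever all }c_l\neq0.
\end{equation}
Let $\pi:H\to\F_p^N$ be a random linear map, with $N=O_\eps(r)$ sufficiently big, and put $R_0(y):=\row(\pi L(y))$.

For $t\leq5$, a random $t$-frame has an $R_0$-solution with probability $1-O(\theta+\eps)$. Indeed, with probability $1-O(\theta)$ there is a multilinear $\psi_0$ such that all the relevant maps $L(\bx c)-\psi_0(c)$ have image in one subspace $H_0$ of dimension $O(r)$. With probability at least $1-\eps$, $\pi$ is injective on $H_0$, so there is a linear $s$ with $s\pi=1$ on $H_0$. Then $\psi:=(1-s\pi)\psi_0$ satisfies $L(\bx c)-\psi(c)=s\pi L(\bx c)$.

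Our task is to choose the solutions consistently. Set aside one sample $a$. Call a $3$-frame \emph{anchored} if $\bx_le_0=a_l$ for all $l$, where $e_0,e_1,e_2$ is the standard basis. For each anchored frame let $\psi_\bx$ be an $R_0$-solution. If there is none, let $\psi_\bx(c)$ be $L(\bx c)$ when all $c_l\neq0$, and zero otherwise.

Let $S\subset[d]$. For $c\in(\langle e_1,e_2\rangle\setminus\{0\})^S$, write $(c,e_0)$ for the tuple with $e_0$ in the other positions. An \emph{$S$-pair} consists of two such tuples $c,\tilde c$ and two random anchored frames $\bx,\tilde\bx$, conditioned on $\bx_lc_l=\tilde\bx_l\tilde c_l=:y_l$ for $l\in S$. The family $(\psi_\bx)$ is \emph{$S$-consistent} if, for every $S$-pair,
$$\Delta:=\psi_\bx(c,e_0)-\psi_{\tilde\bx}(\tilde c,e_0)$$
has small rank.

We achieve this for each $S$ in order of increasing size, preserving multilinearity and \eqref{row}. At each stage, $R(y)$ is the sum of the $R_0(y')$ over all $y'$ such that each $y'_l$ lies in the span of $y_l$ and the $l$-th coordinates of the samples used so far, \emph{other than $a$}. Fix $S$ and the current $R$.

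\emph{Step 1: confining the discrepancy.} Put
$$I(y_S):=\bigcap_{\lambda\in\{0,1\}^S}R(y_S+\lambda a_S,a_{S^c}),\qquad C:=\sum_{u}R(u,a_{S^c}),$$
where $u$ ranges over a product of new batches of samples, one for each $l\in S$. Then $I(y_S)\lesssim C$. To see this, write the intersection as $D(y_l)\cap D(y_l+a_l)$ for some $l\in S$. Since $y_l+a_l$ is independent of $y_l$, we may apply \eqref{pin} inside $D(y_l)$ to place this space, up to a small error, in the sum of the $D(u_l)$ over a batch of samples $u_l$. Now repeat in the other coordinates.

For an anchored frame $\bz$ in the coordinates $S^c$, let $E(y_S,\bz)$ be the space of values $w(e_0)$ of multilinear maps $w:(\F_p^3)^{S^c}\to W$ with $w(c')\in R(y_S,\bz c')$ for all $c'$. Put
$$D(y_S,\bz,\tilde\bz):=C\cap\big(E(y_S,\bz)+E(y_S,\tilde\bz)\big).$$
Let $W_S$ be the sum of these spaces over a batch of sampled arguments. We claim that $\row\Delta\lesssim W_S$ for every $S$-pair.

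The two frames of the pair are restrictions of one uniformly random frame, of dimension $4$ in the coordinates $S$ and $5$ in the others. Comparing $\psi_\bx$ and $\psi_{\tilde\bx}$ with an $R_0$-solution on this frame shows that
$$\row\Delta\subset E(y_S,\bx_{S^c})+E(y_S,\tilde\bx_{S^c})$$
with probability $1-O(\theta+\eps)$. Next, by \eqref{row}, the rows of
$$\Delta_\lambda:=\psi_\bx(c+\lambda e_0,e_0)-\psi_{\tilde\bx}(\tilde c+\lambda e_0,e_0)$$
lie in $R(y_S+\lambda a_S,a_{S^c})$. By multilinearity, $\Delta_\lambda-\Delta$ is a sum of discrepancies belonging to proper subsets $S'$ of $S$. Each has small rank, as one sees by comparison with a third frame which forms an $S'$-pair with both. Hence $\row\Delta\lesssim I(y_S)\lesssim C$. So $\row\Delta\lesssim D(y_S,\bx_{S^c},\tilde\bx_{S^c})$, and the claim follows from \eqref{pin} applied inside $C$.

\emph{Step 2: removing the discrepancy.} Take a further batch $(u^i,\bb^i,\tilde\bb^i)$. Here $u^i$ is a sample in the coordinates $S$, and $\bb^i,\tilde\bb^i$ are sampled $3$-frames in the coordinates $S^c$ which send $e_0$ to $0$. For fixed anchored $\bz$, the arguments $(u^i,\bz+\bb^i,\bz+\tilde\bb^i)$ are independent and uniform. So by \eqref{pin},
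$$W_S\lesssim\sum_iD(u^i,\bz+\bb^i,\bz+\tilde\bb^i).$$
Every $\omega$ in the right-hand side equals $w_\omega(e_0)$ for a multilinear $w_\omega$ with $w_\omega(c')\in R^+(y_S,\bz c')$ for all $c'$ and \emph{all} $y_S$. Here $R^+$ is the updated $R$. We may take $w_\omega$ linear in $\omega$.

Let $\Pi$ be a projection of $W$ onto $W_S$. Let $Q_\bz$ be a projection of $W_S$ onto its intersection with the right-hand side above, so that $1-Q_\bz$ has small rank. With $\bz=\bx_{S^c}$, replace $\psi_\bx(c)$ by
$$\psi_\bx(c)-w_\omega(c_{S^c}),\qquad\text{where }\omega:=Q_\bz\Pi\,\psi_\bx(\bar c_S,e_0).$$
Here $\bar c_l$ is $c_l$ with its $e_0$ component deleted, and all maps act on the factor $W$ of $W\otimes H$.

This preserves multilinearity, and \eqref{row} holds with $R^+$. Nothing changes if $c_l=e_0$ for some $l\in S$, so the earlier consistency properties persist. The new discrepancy differs from $(1-\Pi)\Delta$ by a map of small rank, so it has small rank by Step 1. This gives $S$-consistency.

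Finally, take one more sample $b^*$ and define $L_{\pi,b}(y):=\psi_{(a,y,b^*)}(e_1,\dots,e_1)$. It is within rank $O_\eps(r)$ of $L(y)$ by \eqref{row}. A random triple lies in a random anchored frame $\bx$. By $[d]$-consistency, $L_{\pi,b}$ is within small rank of $\psi_\bx$ at its three points, and $\psi_\bx$ is multilinear with probability $1-O(\theta+\eps)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Suppose that $L$ is $r$-good on $X$ with model $L^*$, and let $L':=L_{\pi,b}$ come from Lemma \ref{core}. With probability at least $3/4$, $L'$ has defect at most $\rho=O(\eps r)$ on all but a proportion $O(\theta+\eps)$ of the triples. Put
$$D(y;u):=\sum_{\omega\in\{0,1\}^d}(-1)^{d-|\omega|}L'(u+\omega y).$$
For fixed $y$ and random $u$, replacing $u_l$ by an independent $u'_l$ changes $D(y;u)$ by a signed sum of errors on uniformly random triples. These are the triples generated by $u_l+y_l,u'_l$ and by $u_l'+y_l,u_l$. So if $\theta$ and $\eps$ are small, then for \emph{every} $y\in X$ there is a map $L^{**}(y)$ within rank $O(\rho)$ of $D(y;u)$ for $99\%$ of $u\in X$.

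For a triple in direction $l$ we have $D(y'';u)=D(y;u)+D(y';u')$, where $u'$ is $u$ shifted by $y_l$ in that coordinate. Hence all defects of $L^{**}$ are $O(\rho)$. Also $\rank(L^{**}-L^*)=O_\eps(r)$ everywhere, as one sees by choosing $u$ so that the points $u+\omega y$ avoid the exceptional set of $L$.

Take a bounded batch of samples $u^i$. Let $L''(y)$ be the first $D(y;u^i)$ which is within rank $O(\rho)$ of more than half of these maps, or $0$ if there is none. If $\eps$ is small and the batch is big enough, then with total probability at least $1/2$ the function $L''$ is $r/2$-good with model $L^{**}$.

Iterate $J$ times, starting from $L^*=L$. The last model has defects less than $1$, so it is multilinear, and it equals the last function outside a set of density $\theta\leq4^{-d-1}$. The distances between successive models sum to $O(r)$.
\end{proof}

\section{Proof of the linearization theorem}\label{lin-sec}

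A \emph{grid} in $G$ is a product of $d$ additive quadruples. A partially defined function \emph{respects} the grid if it is defined at all $4^d$ points and respects each axis-parallel quadruple in it. Let $(P_d)$ denote Theorem \ref{lin} for a given $d$, and let $(S_d)$ be the following statement.

\begin{quote}
If $\phi$ respects a dense set of grids, then on a dense subset of its domain it is the sum of a multilinear map and a degenerate function.
\end{quote}

Both $(P_0)$ and $(S_1)$ are (A). We show that $(S_d)$ implies $(P_d)$ and $(S_{d+1})$.

\begin{lemma}\label{pieces}
Assume $(S_d)$, and let $K'$ be moderate. The domain of any partially defined $\phi$ contains disjoint dense sets, called \emph{pieces}, with the following properties. On each piece, $\phi$ is multilinear plus degenerate. At most a proportion $p^{-K'}$ of all grids are respected and have their first point outside the pieces.
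\end{lemma}

\begin{proof}
Remove pieces greedily. It suffices to show that if a dense set of respected grids have their first point in a set $B$, then a dense set of respected grids lie wholly in $B$.

Fix the quadruples in all directions but one. The respected grids then correspond to the additive quadruples in the graph $\Gamma$ of a partially defined function on $G_l$, whose value lists the values of $\phi$ on a slice. For $\Gamma'\subset\Gamma$, H\"older's inequality for additive energy gives $E(\Gamma',\Gamma,\Gamma,\Gamma)\leq E(\Gamma')^{1/4}|G_l|^{9/4}$. So a condition on the first slice can be imposed on all four slices, at the cost of raising the density to the fourth power. Do this in each direction.
\end{proof}

\begin{proof}[Proof of $(P_d)$]
Let $n:=\lceil C\log(2K)\rceil$ with $C$ sufficiently big. Apply Lemma \ref{rank}(i) to the $n^d$ tuples of basis vectors of an $n$-frame. We obtain a dense set of pairs, each consisting of an additive quadruple in $A$ and an $n$-frame, such that $v\mapsto\Phi(v)(y)$ respects the quadruple for every $y$ in the image $X$ of the frame.

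For each $y\in G$, apply Lemma \ref{pieces} in one variable to $v\mapsto\Phi(v)(y)$. Discard a pair if the first element $v_1$ of its quadruple lies outside the pieces for some $y\in X$. Discard it also if, for some triple in $X$, the three pieces containing $v_1$ have an intersection of density less than $p^{-r}$. There are only $p^{O(n)}$ points and triples in $X$. So most pairs survive, if we choose first $K'$ and then $r$ to be sufficiently big moderate quantities.

Fix a value of $v_1$ for which a dense set of frames survive. Let $L(y)$ be the linear part of $v\mapsto\Phi(v)(y)$ on the piece containing $v_1$, and put $L(y):=0$ if there is no such piece. Each $\Phi(v)$ is multilinear, so all defects of $L$ on the image of a surviving frame are at most $r$.

Apply Proposition \ref{local}. We have $J=O(\log K+\log n)$, so we may assume that $n-m$ exceeds any given constant. Fix a seed which succeeds for a dense set of frames. For each of these frames there are samples $b$ and a grid in $X$ on which $L_{\pi,b}$ equals a multilinear map within rank $O(r)$ of $L$. Choosing the grid at random, we can also arrange that, in each $\F_p^n$, its three generators are linearly independent modulo the coordinate vectors of the samples.

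There are $p^{O(n^2)}$ choices for all these coordinate vectors, so one choice serves for a dense set of frames. For a uniformly random frame, the corresponding grid is uniform and independent of $b$. So we can fix $b$ such that $L':=L_{\pi,b}$ respects a dense set of grids within
$$Y:=\{y:\ v_1\text{ lies in a piece for }y,\ \ \rank(L'(y)-L(y))=O(r)\}.$$

By $(S_d)$, on a dense subset of $Y$ the function $L'$ is a multilinear map $\Psi$ plus a degenerate function. For each $y\in Y$, the function $v\mapsto\Phi(v)(y)-L'(y)v$ is constant on a dense set. Thus $\Phi(v)(y)-\Psi(y)v$ agrees with a degenerate function of $(v,y)$ on a dense set. By Cauchy--Schwarz and Lemma \ref{rank}(ii), $|\Phi(v)-\Phi(v')-\Psi(\cdot)(v-v')|$ is moderate for a dense set of pairs $v,v'\in A$. It remains to fix $v'$.
\end{proof}

\begin{proof}[Proof of $(S_{d+1})$]
Write the variables as $(v,y)$. For each $v$, apply Lemma \ref{pieces} to $\phi(v,\cdot)$, select one piece at random if there are any, and let $\Phi(v)$ be the multilinear part there. For some selection, there is a dense set of pairs of a quadruple $(v_i)$ and a point $y$ such that $y$ lies in the four selected pieces and $\phi(\cdot,y)$ respects the quadruple. By Lemma \ref{rank}(ii), the hypothesis of $(P_d)$ holds. Its conclusion, together with Lemma \ref{rank}(iii) applied in each selected piece, gives $(S_{d+1})$.
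\end{proof}

\section{Symbols of forms of low rank}\label{symbol-sec}

We would like to compare coefficients in identities between forms of low rank, as though the factors were independent variables. In this section we show that this is legitimate for the leading terms, after a moderate enlargement of the set of factors.

For $I\subset[k]$, let $\T_I$ be the space of forms in the variables $x_l\in G$, $l\in I$. A \emph{system} $M$ is a collection of subspaces $M_I\subset\T_I$, for $I\neq\emptyset$, of moderate total dimension. Put
$$\LL_I:=\sum_{\emptyset\neq J\subsetneq I}M_J\otimes\T_{I\setminus J},\qquad\I_I:=\LL_I+M_I,$$
and $\I_\emptyset:=0$. We omit the subscript when $I=[k]$.

\begin{definition}[Patterns and symbols]
A \emph{pattern} $P$ is a non-empty family of disjoint non-empty proper subsets of $[k]$, called \emph{blocks}. The complement $R$ of their union is its \emph{rest}. The \emph{type} of $P$ is the pair $(|P|,|R|)$, and types are ordered lexicographically. Put
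$$\T_P:=\bigotimes_{I\in P}M_I\otimes\T_R.$$
The \emph{symbol} of an element of $\T_P$ is its image in $\bigotimes_{I\in P}(\T_I/\LL_I)\otimes(\T_R/\I_R)$.
\end{definition}

An element of $\T_P$ with zero symbol is a sum of terms of later type, since in each term either a block shrinks or a new block appears.

\begin{proposition}[Comparison of symbols]\label{symbol}
Let $M$ be a system, $P$ a pattern, $I_0\in P$, and $U\subset\T_{I_0}$ a subspace. Let $F\subset[k]$ meet every block of $P$. Then there is a system $M^+\supset M$ with the following property. Suppose that
$$T=T_P+\sum_{P'\neq P}T_{P'}\in U\otimes\T_{[k]\setminus I_0},$$
with each term in the corresponding space $\T_P$ or $\T_{P'}$ of $M$. Suppose that each $P'$ either has type at least that of $P$, or has a block disjoint from $F$. Then the symbol of $T_P$ with respect to $M^+$ has its $I_0$ factor in the image of $U$.
\end{proposition}

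Taking $U=0$, we see that the symbol vanishes if $T=0$. The system $M^+$ does not depend on $T$, so the proposition applies equally to forms with values in any vector space.

We need a lemma on generic points. By a \emph{test algebra} over a field $\K$ we mean a finite-dimensional commutative local algebra with residue field $\K$.

\begin{lemma}\label{generic}
Let $Z$ be an open subset of an affine space over a field $\K$ of characteristic $p$. Let $\varphi(y,\eta)$ be a vector-valued regular function of $y\in Z$ which is linear in $\eta$. Suppose that $d\varphi$ attains its generic rank at $(a,\eta_0)$, and let $\Lambda$ be its image there. Let $\A$ be a test algebra in which all $p$-th powers of elements of the maximal ideal vanish.

If $y\in Z(\A)$ reduces to $a$ and $\varphi(y,\eta_0)=\varphi(a,\eta_0)$, then $\varphi(y,\eta)\in\Lambda\otimes\A$ for all $\eta$.
\end{lemma}

\begin{proof}
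Choose formal coordinates $(u,w)$ at $(a,\eta_0)$, where $u$ consists of $\dim\Lambda$ components of $\varphi-\varphi(a,\eta_0)$. Let $g$ be the composition of $\varphi$ with a functional vanishing on $\Lambda$. The rank is maximal, so $\partial g/\partial w=0$. Hence $g$ is a power series in $u$ and the $p$-th powers of the $w$.

The same is true of each $\partial g/\partial u_i$, and these series have no constant term. At $(y,\eta_0)$ we have $u=0$, and the $p$-th powers of the $w$ vanish. So $dg$ vanishes there. Now apply $dg$ to the tangent vector $(0,\eta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{symbol}]
Let $N\geq2$ bound the total dimension of $M$. For each block $I\neq I_0$ choose $v_I\in I\cap F$, and let $V$ be the set of these indices. Let $Y:=[k]\setminus(I_0\cup V)$, and write $y$ for the variables indexed by $Y$.

\emph{Step 1: a generic point.} Impose the equations $g(y)=0$, for $g\in M_J$ and $J\subset Y$, one variable at a time. Those with $\max J=l$ are linear in $y_l$. Choose a maximal minor of this linear system which is not identically zero on the variety already constructed, and solve by Cramer's rule where it is invertible.

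This gives a variety $Z$, isomorphic to an open subset of an affine space, on which all the $g$ vanish. Conversely, a common zero of the $g$ over a test algebra is a point of $Z$ if its reduction is.

For each block $I\neq I_0$, let $R_I$ be the direct sum of those $M_J$ for which $J\setminus Y=\{v_I\}$ and $J\not\supset I$. Evaluation at $y\in Z$ gives a linear map
$$\Theta_I(y):R_I\oplus M_I\to G^*.$$
Let $\Lambda_I(y)\subset M_I$ be the projection of its kernel, and let $G_I(y)\subset G$ be the annihilator of $\Theta_I(y)R_I$. Shrink $Z$ so that chosen maximal minors of $\Theta_I$ and of its restriction to $R_I$ are invertible. Cramer's rule then gives regular projections onto $\ker\Theta_I(y)$ and onto $G_I(y)$. These are valid over every test algebra, since the larger minors vanish identically. For the same reason, over every test algebra,
\begin{equation}\label{dual}
\{q\mapsto q(v,y):v\in G_I(y)\}\ \text{ is the annihilator of }\Lambda_I(y).
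\end{equation}
Let $\varphi_I(y,\eta)$ be the resulting parametrization of $\Lambda_I(y)$, which is linear in $\eta$.

We define one more function $\varphi_{I_0}(y,\eta)$, with values in $M_{I_0}$. It is the result of evaluating $T_P$ at $y$ and at vectors of $G_I(y)$ in the positions $v_I$. Here $\eta$ ranges over the tensor product of $G^{\otimes V}$ with the space of all decompositions allowed in the proposition, and we apply the projections onto the $G_I(y)$ to the first factor.

All these functions are rational of degree $N^{O(1)}$, and their differentials have rank at most $N$. So the Schwartz--Zippel lemma provides an extension $\K$ of $\F_p$ of degree $O(\log N)$, a point $a\in Z(\K)$, and vectors $\eta_I$, such that $d\varphi_I$ attains its generic rank at $(a,\eta_I)$ for every $I\in P$. We extend scalars to $\K$, and let $\Lambda_I\subset M_I$ be the image of this differential.

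\emph{Step 2: the spaces $\Lambda_I$.} We show that after adding $O(N)$ forms over $\K$ to the system,
\begin{equation}\label{lower}
\Lambda_{I_0}\subset U+\LL_{I_0},\qquad\Lambda_I\subset\LL_I\quad(I\neq I_0).
\end{equation}

Evaluate a term $T_{P'}$ in the way used to define $\varphi_{I_0}$. Suppose first that $P'$ has a block $J$ which misses $V$ and does not contain $I_0$. If $J\subset Y$, the result is zero. Otherwise it is a sum of at most $N$ products, each with a factor on $J\cap I_0\subsetneq I_0$. This covers every $P'$ with a block disjoint from $F$, and every $P'$ with $|P'|>|P|$.

In the remaining case, one block of $P'$ contains $I_0$ and misses $V$, and each other block $J$ contains exactly one $v_I$. The result vanishes by the definition of $G_I(y)$, unless $J\supset I$ for all these blocks. In view of the types, that would force $P'=P$.

Thus $\varphi_{I_0}$ is a $U$-valued function plus a sum of $O(N)$ products $A_iB_i$, where $A_i,B_i$ are forms on complementary proper subsets of $I_0$ depending regularly on $(y,\eta)$. By the product rule, the first inclusion in \eqref{lower} holds once we add the values of the $A_i$ and $B_i$ at $(a,\eta_{I_0})$.

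For the second inclusion, let $\A_I:=\bigoplus_{J\subset I}\T_J$ be the algebra in which products of forms with overlapping variables are zero. It is a test algebra graded by the subsets of $I$, and $p$-th powers vanish on its maximal ideal. We regard the variable $x_l$ as the tautological element of $G\otimes\T_{\{l\}}$.

Let $O$ be the local ring at $(a,\eta_I)$ modulo the square of its maximal ideal, and let $(y,\eta)$ be the universal point over $O$. Let $y'$ be obtained from $y$ by adding $x_l$ for each $l\in I\setminus\{v_I\}$. Divide $\A_I\otimes O$ by the homogeneous components of the $g(y')$, where $g$ runs over bases of the $M_J$ with $J\subset Y$. Over this quotient, $y'$ is a point of $Z$. So there is $\rho$ with coefficients in the quotient such that
$$\Theta_I(y')\big(\rho,\varphi_I(y',\eta)\big)=0.$$

Evaluate this at $x_{v_I}$ and take the component of degree $I$. One term is the form $\varphi_I(y,\eta)$ itself. Every other term is a multiple of a component, of degree strictly contained in $I$, of $q(x_{v_I},y')$ for a basis element $q$ of $R_I\oplus M_I$. The components by which we divided also have non-empty degrees strictly contained in $I$. So $\varphi_I$ is a sum of $O(N)$ products over $O$, and the product rule gives the second inclusion.

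\emph{Step 3: the rest.} Let $y$ be obtained from $a$ by adding $x_l$ for each $l\in R$. Let $\A$ be the quotient of $\A_R$ by the homogeneous components of the $g(y)$ and of the coordinates of
$$\varphi_I(y,\eta_I)-\varphi_I(a,\eta_I),\qquad I\in P.$$
These are $O(N)$ forms on non-empty subsets of $R$, and we add them to the system.

By Lemma \ref{generic}, over $\A$ we have $\varphi_I(y,\eta)\in\Lambda_I\otimes\A$ for all $I$ and $\eta$. Let $t_I$, for $I\neq I_0$, be functionals on $M_I$ vanishing on $\Lambda_I$. By \eqref{dual}, they are given by evaluation at vectors of $G_I(y)$. Hence $T_P$, contracted with the $t_I$ and evaluated at $a_R+x_R$, lies in $\Lambda_{I_0}\otimes\A$. Taking the component of degree $R$ and using \eqref{lower}, we obtain the conclusion over $\K$.

Finally, let $M^+$ be spanned by $M$ and the coordinates of the added forms in a basis of $\K$ over $\F_p$. Its dimension is $O(N\log N)$. The conclusion for $M^+$ is a linear condition defined over $\F_p$ which holds over $\K$, so it holds over $\F_p$.
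\end{proof}

\section{Proof of the symmetrization theorem}\label{sym-sec}

Let $F\subset[k]$ with $|F|\geq2$, and let $\Gamma:=\Sym(F)$ permute the variables. A \emph{marked family} is a tuple $(\tau_i)_{i\in F}$ with $\gamma\tau_i=\tau_{\gamma i}$ for $\gamma\in\Gamma$. It is determined by one member $\tau_i$, which can be any form symmetric in $F\setminus\{i\}$. Its \emph{coboundary} $\beta=d\tau$ is given by $\beta_{ij}:=\tau_j-\tau_i$, and satisfies
\begin{equation}\label{cocycle}
\gamma\beta_{ij}=\beta_{\gamma i,\gamma j},\qquad\beta_{ij}+\beta_{jl}=\beta_{il}.
\end{equation}
If $p=2$ and $q$ is symmetric of degree $|F|/2$, another solution of \eqref{cocycle} in $\T_F$ is
$$w(q)_{ij}:=\sum_{i\in B,\ j\notin B}q(x_B)\,q(x_{F\setminus B}).$$
We have
\begin{equation}\label{wadd}
w(q+q')=w(q)+w(q')+d[q,q'],\qquad[q,q']_i:=\sum_{B\ni i}q(x_B)\,q'(x_{F\setminus B}).
\end{equation}
We also use the notation $[q,q']$ when the two degrees are different.

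To motivate the argument, consider a model case. Let $k=|F|=4$, and suppose that each $\beta_{ij}$ is a combination of the three products $q(x_B)q(x_{B^c})$, for one symmetric bilinear form $q$ of high rank. By equivariance, each coefficient depends only on whether $B$ separates $i$ from $j$. Call it $b$ if it does, and $b'$ otherwise. The second condition in \eqref{cocycle} reads $b'=2b=0$. So $\beta=0$ if $p$ is odd, and $\beta=b\,w(q)$ if $p=2$. In general we shall make a similar computation with symbols.

\begin{proposition}\label{poincare}
Let $M$ be a system and $H$ a vector space.
\begin{itemize}
\item[(i)] Let $\alpha$ be a marked family in $\T\otimes H$ with $d\alpha$ in $\LL\otimes H$. After enlarging $M$, there is a marked family $\tau$ in $\LL\otimes H$ such that
$$d(\alpha-\tau)=\sum_\nu w(q_\nu)\otimes h_\nu,$$
with moderately many terms. The sum is empty unless $p=2$, $F=[k]$ and $k$ is even.
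\item[(ii)] Let $p=2$ and $F=[k]$. Let $q_\nu$ be moderately many symmetric forms of degree $k/2$ in $\LL_{[k/2]}$. After enlarging $M$, every $w(q_\nu)$ is the coboundary of a marked family in $\LL$.
\end{itemize}
\end{proposition}

\begin{corollary}\label{lift}
Let $M$ be a $\Gamma$-invariant system. There is a system $M^+\supset M$, with associated spaces $\LL^+$ and $\I^+$, such that the following hold.
\begin{itemize}
\item[(a)] Unless $p=2$ and $F=[k]$, every form which is $\Gamma$-invariant modulo $\LL$ is congruent modulo $\LL^+$ to an invariant form.
\item[(b)] In all cases, every form which is invariant modulo $\I$ is congruent modulo $\I^+$ to an invariant form.
\item[(c)] Let $p=2$ and $F=[k]$. To the forms $n$ which are invariant modulo $\LL$ one can attach linearly marked families $\theta(n)$, with $\theta(n)_i\equiv n$ modulo $\LL^+$ and $d\theta(n)=\sum_\nu c_\nu(n)w(q_\nu)$.
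\end{itemize}
\end{corollary}

\begin{proof}
Take $H$ to be the dual of the space of forms invariant modulo $\LL$. Apply Proposition \ref{poincare}(i) to the tautological element, enlarging the set of symmetric variables one at a time. This gives (a) and (c). Among the forms invariant modulo $\I$, those which are invariant modulo $\LL$ and have all $c_\nu=0$ form a subspace of moderate codimension. Adding a complement to $M_{[k]}$ gives (b).
\end{proof}

Theorem \ref{sym} follows from (a) and (c), together with \eqref{wadd} and Proposition \ref{poincare}(ii). The last two also give the following supplement to (c), in which $\chi(n):=\sum_\nu c_\nu(n)q_\nu$.

\begin{itemize}
\item[(d)] Suppose that $\chi$ maps a space of forms $n$, of moderate dimension, into the space $\LL_{[k/2]}$ of some system. Then modulo the space $\LL$ of a larger system, all these $n$ are congruent to symmetric forms.
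\end{itemize}

\begin{proof}[Proof of Proposition \ref{poincare}]
We induct on $k$, so (a)--(d) are available for proper subsets of the variables. We shall enlarge $M$ a bounded number of times, always keeping it $\Gamma$-invariant.

Call a pattern \emph{inert} if it has a block disjoint from $F$. Suppose that, apart from inert terms, the current coboundary $\beta=d\alpha$ is a sum of terms of type at least $t$. We aim to remove the terms of type $t$ by subtracting from $\alpha$ a marked family in $\LL\otimes H$.

Let $P$ be a non-inert pattern of type $t$, and let $b^P_{ij}$ be the symbol of the corresponding term of $\beta_{ij}$. By Proposition \ref{symbol}, after an enlargement the symbols satisfy \eqref{cocycle}, with $\Gamma$ permuting the patterns. So it suffices to treat one $P$ in each orbit, and we drop the superscript.

\emph{Case 1: $F$ lies in a block $B$.} Then $P=\{B\}$. Fix $i\neq j$. Apply Proposition \ref{symbol} to $\beta_{ij}$, with $U$ the space of all $\theta_j-\theta_i$ for marked families $\theta$ in $\T_B$. It follows that $b_{ij}$ is the symbol of the coboundary of a moderate sum $\sum\theta^\nu\otimes c_\nu$. Add the $\theta^\nu$ to $M$ and subtract this sum.

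\emph{Fixed points.} From now on, $F$ meets at least two \emph{parts} of $P$, where a part is a block or the rest. The $b_{ij}$ lie in $\NN:=\bigotimes_BN_B\otimes H$. Here $N_B$ is the image of $M_B$ in $\T_B/\LL_B$ for a block, and $N_R:=\T_R/\I_R$.

The stabilizer of $P$ is $Y\rtimes W$. Here $Y:=\prod_BS_B$ with $S_B:=\Sym(B\cap F)$, and $W$ permutes the blocks of equal size contained in $F$, by order-preserving maps. Fix $i_0\in F$ and put $p_i:=b_{i_0i}$. The formula $\gamma*o:=\gamma o+b_{i_0,\gamma i_0}$ defines an affine action of the stabilizer on $\NN$, with $\gamma*p_i=p_{\gamma i}$. A fixed point $o$ gives an equivariant solution $\tau_i:=p_i-o$ of $b_{ij}=\tau_j-\tau_i$.

By the K\"unneth formula, the restriction map $H^1(Y,\NN)\to\bigoplus_BH^1(S_B,\NN)$ is injective. Each $S_B$ fixes a point, namely $p_i$ for any $i\in F\setminus B$. Hence $Y$ fixes a point.

The remaining obstruction lies in $H^1(W,\NN^Y)$. The space $\NN^Y=\bigotimes N_B^{S_B}\otimes H$ has a basis permuted by $W$, whose stabilizers are products of symmetric groups on sets of blocks. By Shapiro's lemma, $H^1(W,\NN^Y)$ is a sum of groups of homomorphisms from these stabilizers to $\F_p$. So it vanishes for odd $p$.

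For $p=2$ the obstruction is detected on transpositions $s$ of two blocks $B,B'$. Suppose that there is $i\in F\setminus(B\cup B')$, and let $o$ be fixed by $Y$. Then $s*o-o=(s-1)(o-p_i)$, and $o-p_i$ is invariant under $S_B\times S_{B'}$. Projecting the other tensor factors onto their invariants gives $s*o-o\in(s-1)\NN^Y$. So the obstruction vanishes on $s$.

Call $P$ \emph{exceptional} if $p=2$ and $P$ consists of two blocks with union $F$. We have shown that a fixed point exists when $P$ is not exceptional.

\emph{Case 2: $P$ is not exceptional.} We must lift the $\tau_i$ to a marked family. The factor of $\tau_i$ on a part $B$ is invariant under $\Sym((B\cap F)\setminus\{i\})$. After an enlargement, (b) for the rest and (a) for the blocks give linear maps which lift such invariants to exactly invariant forms. Choose these maps compatibly with the action of $\Gamma$, and add the lifts on blocks to $M$. Their tensor products, summed over the orbit of $P$, give a marked family whose coboundary has the symbols $b_{ij}$, as required.

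There is one gap: (a) does not cover blocks $B\subset F\setminus\{i\}$ when $p=2$. For a block $B\subset F$, let $E_B\subset N_B^{S_B}$ consist of the classes of exactly symmetric forms. Let $\pi_B$ be a projection of $N_B$ with kernel $E_B$, chosen compatibly with $W$. We need to arrange that $\pi_B\tau_i=0$ for $i\notin B$.

If $i,j\notin B$, then $\beta_{ij}$ is symmetric in $B$. So, by Proposition \ref{symbol} with $U$ the space of symmetric forms, we may assume from the start that
\begin{equation}\label{liftable}
\pi_Bb_{ij}=0\qquad(i,j\notin B).
\end{equation}
Thus $o_B:=\pi_B\tau_i$ does not depend on $i\notin B$, and it is $Y$-invariant. Since $P$ is not exceptional, any two such blocks are both missed by some $i$. Hence $\pi_Bo_{B'}=\pi_{B'}o_B$.

For a non-empty set $\mathcal S$ of such blocks, $o_{\mathcal S}:=(\prod_{B\in\mathcal S}\pi_B)o_{B_0}$ is therefore independent of $B_0\in\mathcal S$. The vector $o':=\sum_{\mathcal S}o_{\mathcal S}$ is invariant under $Y\rtimes W$, and $\pi_Bo'=o_B$ by inclusion--exclusion. Replacing $o$ by $o+o'$ closes the gap.

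\emph{Case 3: $P=\{B,B'\}$ is exceptional.} By \eqref{liftable}, there are $Y$-fixed points $o_1,o_2$ such that $\tau_i:=p_i-o_1$, for $i\in B$, is killed by $\pi_{B'}$, and $\tau_j:=p_j-o_2$, for $j\in B'$, is killed by $\pi_B$. If $|B|=|B'|$ we take $o_2:=s*o_1$. These $\tau_i$ can be lifted as before. What remains of $b_{ij}$ is zero if $i,j$ lie in the same block, and otherwise equals
$$a:=o_2-o_1\in\NN^Y.$$
If $|B|=|B'|$, then $a$ is $s$-invariant. We claim that after an enlargement
\begin{equation}\label{second}
\pi_B\pi_{B'}a=0.
\end{equation}

To prove this, lift the two block factors of $a$ to marked families by (c), and lift its remaining factor arbitrarily. Let $\beta^0_{ij}$ be the sum of these lifts over all exceptional patterns separating $i$ and $j$, using the members marked by $i$ and $j$. Then $\beta^0$ is equivariant. For distinct $i,j,l$, the sum
\begin{equation}\label{error}
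\beta^0_{ij}+\beta^0_{jl}+\beta^0_{il}
\end{equation}
is obtained as follows: in each pattern separating two of the indices from the third, apply $d$ to the factor containing the two. By (c), \eqref{error} consists of terms with three blocks whose union is $F$. Let $t'$ be their type.

The family $\beta':=\beta-d\tau-\beta^0$ has no terms of type $t$, and satisfies \eqref{cocycle} up to terms of type $t'$. Case 2 therefore removes from it all the types before $t'$. Suppose this done.

Let $|B|$ be even, and consider the symbols $b'$ of $\beta'$ at a pattern $\{B_1,B_2,B'\}$, where $B=B_1\cup B_2$ and $|B_1|=|B_2|$. Let $s'$ exchange $B_1$ and $B_2$, and take $i\in B_1$, $j=s'i$ and $l\in B'$. By Proposition \ref{symbol}, $b'_{ij}+b'_{jl}+b'_{il}$ is the symbol of \eqref{error}. Apply $\pi_{B'}$. It kills $b'_{ij}$, as in \eqref{liftable}. It also kills those terms of \eqref{error} whose factor on $B'$ is one of the $q_\nu$. Since $b'_{jl}=s'b'_{il}$, we obtain
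$$\sum_\nu q_\nu\otimes q_\nu\otimes(c_\nu\otimes\pi_{B'})a=(1+s')\pi_{B'}b'_{il}.$$

Apply the same functional to the first two factors. This kills the right-hand side. As $c^2=c$ in $\F_2$ and the functional is arbitrary, we get $(\bar\chi\otimes\pi_{B'})a=0$, where $\bar\chi$ is $\chi$ modulo $\LL_{B_1}$. The same holds trivially if $|B|$ is odd, since then $\chi=0$. Thus $a$ is a sum of a tensor with $B$ factor in $\ker\bar\chi$ and a tensor with $B'$ factor in $\ker\pi_{B'}$. By (d), $\ker\bar\chi$ maps into $E_B$ after an enlargement. This proves \eqref{second}.

Now return to $\beta$, with the enlarged system. By \eqref{second} we can write
$$a=a_1+a_2+\sum_\nu e_\nu\otimes e_\nu\otimes c_\nu,$$
where $a_1,a_2\in\NN^Y$, $\pi_{B'}a_1=0$, $\pi_Ba_2=0$, and the $e_\nu$ form a basis of $E_B$. The last sum is present only if $|B|=|B'|$, and then $a_2=sa_1$. Absorb $a_1$ into $o_1$ and $a_2$ into $o_2$. What remains is the symbol of $\sum w(q_\nu)\otimes c_\nu$, where now $q_\nu$ is a symmetric lift of $e_\nu$ and $c_\nu$ is lifted to $\T_{[k]\setminus F}\otimes H$. This family satisfies \eqref{cocycle} exactly, so we set it aside. All later types fall under Case 2, which uses only \eqref{cocycle}.

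\emph{Conclusion.} After the last type, $d\alpha$ is the sum of $\sum w(q_\nu)\otimes c_\nu$ and inert terms. If $F=[k]$ there are no inert terms, and (i) is proved.

Otherwise the inert terms lie in $\T_F\otimes\I_{[k]\setminus F}\otimes H$. Choose a projection of $\T_{[k]\setminus F}$ onto $\I_{[k]\setminus F}$, and subtract from $\alpha$ its image under this projection. Then the $\T_F$ factor of $d\alpha$ lies in the space of those combinations of the $w(q_\nu)$ which are coboundaries. Add marked families with these coboundaries to $M_F$. Since $F\neq[k]$, this gives (i) with an empty sum.

For (ii), the family $\sum w(q_\nu)\otimes h_\nu$, with linearly independent $h_\nu$, consists of terms of type later than the exceptional one. So only Case 2 occurs.
\end{proof}

\section{Proof of the inverse theorem}\label{main-sec}

For later use, the first two lemmas allow $f$ to be defined on a finite abelian group $\tilde G$ with a surjection onto the vector space $G$. Forms on $G$ are pulled back to $\tilde G$. Except in Lemma \ref{cover}, we take $\tilde G=G$. All functions are $1$-bounded.

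\begin{lemma}\label{calculus}
Let $f$ realize a form $\alpha$ of degree $k$.
\begin{itemize}
\item[(i)] If $\alpha'\approx\alpha$, then $f$ realizes $\alpha'$. If $\alpha'$ is realized, so are $\alpha\pm\alpha'$. Every pullback of $\alpha$ by a linear map is realized.
\item[(ii)] Given a partition into $p^{K'}$ sets with $K'$ moderate, the restriction of $f$ to one of them realizes $\alpha$.
\item[(iii)] We have $\gamma\alpha\approx\alpha$ for all permutations $\gamma$.
\item[(iv)] If $\alpha$ is moderate, then $\|f\|_{U^k}$ is large.
\end{itemize}
\end{lemma}

\begin{proof}
The function $u(h):=\E_x\partial_hf(x)e_p(-\alpha(h))$ is positive definite in each $h_i$. This property survives averaging in the other variables. Two positive definite functions satisfy $\E uu'\geq\E u\,\E u'$, and the mean of such a function over a subgroup is at least its mean over the group. Applied one variable at a time, both inequalities extend to functions like $u$.

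Taking $u'=e_p(\alpha-\alpha')$ gives the first claim of (i), and with $\alpha'=0$ it gives (iv). For sums, use $f(x)f'(x+a)$ with $a$ random. For negatives, conjugate. For pullbacks, compose a random translate of $f$ with the map.

For (ii), consider \eqref{real} with different functions at the $2^k$ vertices. With the other directions fixed, the average over $x$ and $h_i$ is a product of two Fourier coefficients, one for each face. So the usual proof of the Gowers--Cauchy--Schwarz inequality applies. Hence the $2^k$-th root of \eqref{real} obeys the triangle inequality in $f$.

Part (iii) is the symmetry argument of \cite{gt}. Fix $x$ and all but two of the $h_i$, and let $A$ be the resulting bilinear form. For a dense set of choices, $|\E\, b_1(h)b_2(h')b_3(h+h')e_p(-A(h,h'))|$ is large, with $b_i$ bounded. Apply Cauchy--Schwarz to duplicate $h'$ as $h''$, and fix $h+h'+h''$. This shows that $e_p(A(h'',h')-A(h',h''))$ has large correlation with a product of bounded functions of $h'$ and of $h''$. So its rank is moderate.
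\end{proof}

\begin{lemma}\label{top}
Let $k\geq2$. Suppose that $|\E\,\partial_af\,e(-P_a)|$ is large for all $a$ in a dense set $A$, where the $P_a$ are polynomials of degree at most $k-1$.
\begin{itemize}
\item[(i)] For a dense set of additive quadruples in $A$, the polynomial
$$\Xi(x):=(P_{a_1}-P_{a_2})(x)-(P_{a_3}-P_{a_4})(x+a_1-a_3)$$
has $|\E e(\Xi)|$ large.
\item[(ii)] Suppose that $d^{k-1}P_a$ is a form on $G$ which depends only on the image of $a$ in $G$. Then $f$ realizes a form of degree $k$.
\end{itemize}
\end{lemma}

\begin{proof}
Add constants to the $P_a$ to make the correlations positive. The kernel $1_A(y-x)e(P_{y-x}(x))$ then has large correlation with $f(y)\overline{f(x)}$. So its box norm is large, which is (i).

By monotonicity of the Gowers norms, $d^{k-1}\Xi$ is moderate for these quadruples. Theorem \ref{lin} and (B) now give forms $\alpha,\alpha_1$ with $d^{k-1}P_a\approx\alpha(a,\cdot)+\alpha_1$ for a dense set of $a\in A$. For these $a$, the function $\partial_af$ realizes $\alpha(a,\cdot)+\alpha_1$, by Lemma \ref{calculus}(i). The other $a$ contribute non-negatively, so
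$$\E_h\,e_p(-\alpha_1(h))\ \E_{x,a}\,\partial_a\partial_hf(x)e_p(-\alpha(a,h))$$
is large. The inner average is non-negative, so we may delete the factor $e_p(-\alpha_1(h))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, given Theorem \ref{int}]
We induct on $k$. The case $k=1$ is Fourier analysis. If $\|f\|_{U^{k+1}}$ is large, then $\|\partial_af\|_{U^k}$ is large for a dense set of $a$. By induction and Lemma \ref{top}, $f$ realizes a form $\alpha$ of degree $k$. By Theorem \ref{int}, $\alpha\approx d^kP$. Then $fe(-P)$ realizes a moderate form, so its $U^k$ norm is large. Apply the induction hypothesis once more.
\end{proof}

\section{Proof of the integration theorem}\label{int-sec}

We prove Theorems \ref{main} and \ref{int} by a joint induction. So in proving Theorem \ref{int} in degree $k$, we may use both theorems in all lower degrees.

\subsection{Odd characteristic}

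Here symmetrization is always possible, and the remaining issue is the symmetry of $\kappa\sigma$.

\begin{lemma}\label{cover}
Let $p$ be odd, and let $\sigma$ be a realized symmetric form of degree $p+1$. Then the bilinear form $\kappa\sigma(x,y)-\kappa\sigma(y,x)$ is moderate.
\end{lemma}

\begin{proof}
Let $G=\F_p^n$ and $\tilde G:=(\Z/p^2\Z)^n$, and put $A:=\kappa\sigma$. A suitable combination of the products $\prod\binom{x_i}{m_i}$ with $\sum m_i=p+1$ gives $\tilde P:\tilde G\to\F_p$ with $d^{p+1}\tilde P=\sigma$. If $f$ realizes $\sigma$, then $g:=fe_p(-\tilde P)$ has large $U^{p+1}(\tilde G)$ norm. On $\F_p$-valued functions we have $\Delta_{pz}=\Delta_z^p$. Hence
\begin{equation}\label{quasi}
g(x+pz)=c(z)\,e_p(-A(z,x))\,g(x),\qquad|c(z)|=1.
\end{equation}

Suppose that $g$ satisfies \eqref{quasi} and has large $U^{m+1}$ norm, where $3\leq m\leq p$. Each $\partial_ag$ is a character of $\tilde G$ times a function on $G$. It changes by an affine phase when $a$ changes by an element of $p\tilde G$. So Theorem \ref{main} in degree $m-1\geq2$ verifies the hypotheses of Lemma \ref{top}(ii), and $g$ realizes a form of degree $m$ on $G$.

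By Lemma \ref{calculus}, Theorem \ref{sym} and (D), we may take this form to be $d^mP$ for a polynomial $P$ on $G$. Then $ge(-P)$ satisfies \eqref{quasi} and has large $U^m$ norm. Repeating this, we may assume that $\|g\|_{U^3}$ is large.

For a dense set of $a$, choose a character $\chi_a:\tilde G\to\R/\Z$ at which $\partial_ag$ has a large Fourier coefficient. By \eqref{quasi} we have $p\chi_a=-A(\cdot,a)$, and we may arrange that the graph of $a\mapsto\chi_a$ is invariant under the group $N:=\{(pz,-A(z,\cdot))\}$. By Lemma \ref{top}(i), the graph has large normalized additive energy.

Apply the Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke's inequality modulo $N$. We get an $N$-invariant part $\Gamma$ of the graph, lying over a dense set of $a$, whose $(p+1)$-fold sumset has size at most $p^{K'}|\Gamma|$ with $K'$ moderate. For $(a,\chi_a)\in\Gamma$, this sumset contains the translate of $\Gamma$ by
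$$p(a,\chi_a)-(pa,-A(a,\cdot))=(0,A(a,\cdot)-A(\cdot,a)).$$
Distinct translates of this kind are disjoint. So the linear map $a\mapsto A(a,\cdot)-A(\cdot,a)$ takes at most $p^{K'}$ values on a dense set, and its rank is moderate.
\end{proof}

Now let $\alpha$ be realized. By Lemma \ref{calculus} and Theorem \ref{sym}, we may assume that $\alpha=\sigma$ is symmetric. By (D) we may assume that $k>p$. For a dense set of $z\in G^{k-p-1}$, the form $\sigma(\cdot,z)$ is realized by $\partial_zf$. So Lemma \ref{cover} gives
\begin{equation}\label{ncsm}
\kappa\sigma(x,y,z)\approx\kappa\sigma(y,x,z).
\end{equation}

We show by induction on the degree that a symmetric form satisfying \eqref{ncsm} differs from an integrable form by a moderate form. The form $\kappa\sigma$ is symmetric in all variables but the first. So \eqref{ncsm} and Theorem \ref{sym} give $\kappa\sigma\approx\sigma'$ with $\sigma'$ symmetric.

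If $\sigma'$ has degree at most $p$, it is integrable. Otherwise Lemma \ref{contract}(i) gives $\kappa\sigma'(y,x,z)\approx\kappa^2\sigma(x,y,z)$, which is symmetric in $x$ and $y$. Then $\sigma'$ satisfies \eqref{ncsm}, and the induction hypothesis applies to it. In both cases Lemma \ref{contract}(ii) finishes the proof.

\subsection{Characteristic two}

From now on $p=2$. If $k=2$, setting $x_1=x_2$ in \eqref{obst} gives $q=0$, and we are done by Theorem \ref{sym} and (D). So let $k\geq3$.

\begin{lemma}\label{double}
If $\alpha$ is realized and is symmetric in its first two variables, then $\kappa\alpha$ is realized.
\end{lemma}

\begin{proof}
Let $f$ realize $\alpha$. For $a$ in a dense set $N$, the function $\partial_af$ realizes $\alpha(a,\cdot)$. Cover $G$ by at most $|G|/|N|$ translates of $N+N$. By Lemma \ref{calculus}(ii), we may assume that $f$ is supported in one of them. Then, by Lemma \ref{calculus}(i), $\alpha(a,\cdot)$ is realized whenever $g_a(x):=f(x)f(x+a)$ is not identically zero.

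For $z\in G^{k-2}$, choose a quadratic $P_z$ with $d^2P_z=\alpha(\cdot,\cdot,z)$, and put $\phi_z:=\partial_zf\,e(-P_z)$. Then $\E_z\|\phi_z\|_{U^2}^4$ is large. After adding linear functions to the $P_z$, so is $\E_z|\E\phi_z|^4$. Therefore
$$\E_{a,z}|\E_x\phi_z(x)\phi_z(x+a)|^2$$
is large. Up to a constant, $P_z(x)+P_z(x+a)$ equals $\kappa\alpha(x,z)+\alpha(a,x,z)$. So for some $a$, the function $g_a$ realizes $\kappa\alpha+\alpha(a,\cdot)$. Now subtract $\alpha(a,\cdot)$.
\end{proof}

Combining this with the induction hypothesis and Lemma \ref{contract}(ii), we obtain Theorem \ref{int} for symmetric forms. In view of Theorem \ref{sym}(ii), only the following remains.

\begin{lemma}\label{fermion}
If a realized form $\theta$ of degree $k=2j\geq4$ is symmetric in its first $k-1$ variables and satisfies \eqref{obst}, then $q$ is moderate.
\end{lemma}

\begin{proof}
Suppose first that $j=2$. Evaluating \eqref{obst} at $(x,z,x,z)$ gives
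$$\kappa\theta(x,z,z)+\kappa\theta(z,x,x)=q(x,x)q(z,z)+q(x,z).$$
By Lemma \ref{double} and induction, $\kappa\theta\approx\sigma$ with $\sigma$ integrable. By (D), $\sigma(x,z,z)=\sigma(z,x,x)$. By (C), $\kappa\theta(\cdot,z,z)=\sigma(\cdot,z,z)$ for all $z$ in a dense set. So on the span of this set, the bilinear form $q$ agrees with the bilinear form $q(x,x)q(z,z)$, which has rank at most one. Thus $q$ is moderate.

Now let $j\geq3$. We identify a form which is symmetric in all but its last variable with the marked family it generates, so that $d\theta=w(q)$.

\emph{Step 1: a standard form.} For $S\subset[j]$, pull $\theta$ back by the map $(x_1,\dots,x_j)\mapsto\sum_{l\in S}x_l$ from $G^j$ to $G$, and sum over $S$. The corresponding sum of pullbacks of $q$ is $d^jQ$, where $Q(x_1,\dots,x_j):=q(x_1,\dots,x_j)$. If $d^jQ$ is moderate then so is $q$. So by \eqref{wadd} and Lemma \ref{calculus}(i), we may assume that $q=d^jQ$, where $Q=\sum Q_\mu$ is a sum of monomials, each in $j$ distinct coordinates.

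Let $D_a$ denote the formal derivative in direction $a$, and put
$$P_a:=\sum_{\mu<\nu}Q_\mu\,D_aQ_\nu,\qquad\theta_0(h;a):=d^{k-1}P_a(h).$$
Each $P_a$ is classical, and it depends linearly on $a$. Modulo polynomials of degree less than $k-2$, we have
$$\Delta_{a'}P_a+\Delta_aP_{a'}=\sum_{\mu\neq\nu}D_aQ_\mu\, D_{a'}Q_\nu=D_aQ\,D_{a'}Q,$$
because the terms with $\mu=\nu$ have degree at most $j<k-2$. Hence $d\theta_0=w(q)$.

So $\theta-\theta_0$ is symmetric, and $\kappa(\theta-\theta_0)=\kappa\theta$ is realized by Lemma \ref{double}. By induction and Lemma \ref{contract}(ii), $\theta-\theta_0$ differs from an integrable form by a moderate one. Integrable forms are realized, so $\theta_0$ is realized by some function $f$.

\emph{Step 2: the next term of $\partial_af$.} For a dense set of $a$, the function $\partial_af\,e(-P_a)$ has large $U^{k-1}$ norm. So it has large correlation with the phase of a polynomial of degree at most $k-2$. Let $\rho(a)$ be the $(k-2)$-th derivative of that polynomial, which is a symmetric form.

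Apply Lemma \ref{top}(i). Since $P_a$ is linear in $a$, the polynomial $\Xi$ has degree at most $k-2$. Its top derivative gives
\begin{equation}\label{quad}
\sum_{i=1}^4\rho(a_i)\approx\theta_0(a_1+a_3,\cdot\,;a_1+a_2)
\end{equation}
for a dense set of additive quadruples.

Let $\theta'(a,a')$ be the form of degree $k-2$ obtained by putting $a,a'$ in the first two variables of $\theta_0$. By \eqref{obst}, and since $j\geq3$, it differs from $\theta_0(a,\cdot\,;a')$ by a form of bounded partition rank. It is alternating in $(a,a')$, since the $P_a$ are classical. So it is the polarization of the quadratic map
$$m(a):=\sum_{l<l'}a_la_{l'}\,\theta'(e_l,e_{l'}),$$
where $a_l$ now denotes a coordinate of $a$. Thus \eqref{quad} says that $\rho+m$ satisfies the hypothesis of Theorem \ref{lin}. We obtain an affine map $\Psi$ with
\begin{equation}\label{affine}
\rho(a)+m(a)\approx\Psi(a)
\end{equation}
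for a dense set of $a$.

\emph{Step 3: comparing symbols.} Split the $k-2$ variables into halves $B,B'$, and let $s$ be the order-preserving involution exchanging them. Write $w(\cdot)$ also for the member of that family indexed by the last variable and its image under $s$. Put $q_a:=q(a,\cdot)$ and $q_{a,a'}:=q(a,a',\cdot)$. By \eqref{obst},
$$d\theta'(a,a')=d[q_a,q_{a'}]+d[q_{a,a'},q].$$
Summing and using \eqref{wadd}, we find that
$$(1+s)m(a)=w(q_a)+\sum_la_lw(q_{e_l})+(1+s)\tau'_a,$$
where $\tau'_a$ has bounded partition rank. Since $(1+s)\rho(a)=0$, \eqref{affine} gives
\begin{equation}\label{final}
w(q_a)=\omega(a)+(1+s)\tau_a
\end{equation}
for $a$ in a dense set $A$, where $\omega$ is affine and each $\tau_a$ is moderate.

In particular $\omega(a)$ is moderate on $A$. So the linear part of $\omega$, viewed as a form of degree $k-1$, is moderate. Take a decomposition of it. Shrink $A$ so that those factors which depend on $a$ alone are constant on $A$. Every other term has a factor which is independent of $a$ and involves a proper non-empty subset of the remaining variables. Together with a decomposition of one $\omega(a_0)$, $a_0\in A$, these factors give a single system $M^0$ whose space $\LL$ contains $\omega(a)$ for all $a\in A$. Identify $\T_B$ with $\T_{B'}$ by $s$, and put $E:=M^0_B+M^0_{B'}$.

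Fix $a\in A$. Extend $M^0$ to an $s$-invariant system containing both factors of every term in \eqref{final}. All terms then belong to patterns with two blocks and empty rest. By Proposition \ref{symbol}, after an enlargement, the symbols at $\{B,B'\}$ satisfy
$$q_a\otimes q_a\in E\otimes\T_{B'}+\T_B\otimes E+\operatorname{im}(1+s).$$
Let $\psi$ be any functional vanishing on $E+\LL_B$. Applying $\psi\otimes\psi$ gives $\psi(q_a)=0$. Hence $q_a$ differs from an element of $E$ by a moderate form.

The space $E$ does not depend on $a$ and has moderate dimension. By the pigeonhole principle, $q_{a-a'}$ is moderate for a dense set of differences $a-a'$. So $q$ is moderate.
\end{proof}

This completes the proof of Theorem \ref{int}, and with it the proof of Theorem \ref{main}.

\begin{remark}
Logarithmic factors are lost in two places. One is the dimension of the frames in Section \ref{lin-sec}. The other is the degree of the field extension in Section \ref{symbol-sec}. All the other steps are linear in $K$.
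\end{remark}

\end{document}
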